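\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bO}{\mathbf O}
\newcommand{\bo}{\mathbf o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
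\newcommand{\fv}{\mathfrak v}
\newcommand{\fy}{\mathfrak y}
\newcommand{\UC}{\operatorname{UC-lim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}}

\title{The optimal step in the structure theorem\\ for polynomial return-time sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in a minimal system, the return times of $d$ open sets along essentially distinct polynomials agree with those in the maximal $(d-1)$-step pronilfactor, outside a set that is not piecewise syndetic. The step does not depend on the degrees of the polynomials and cannot be lowered. This sharpens theorems of Glasscock, Koutsogiannis, Le, Moreira, Richter, and Robertson and of Kousek. The main ingredient is a proof of the conjecture, going back to Bergelson, Leibman, and Lesigne, that a family of $\ell\ge2$ essentially distinct non-constant polynomials has Host--Kra complexity at most $\ell-1$. We also characterize the admissible steps for each individual tuple. Finally, we show that the exceptional set can have density close to one and that the interiors in the statement cannot be removed.
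\end{abstract}

\tableofcontents

\section{Introduction}

By a \emph{system} we mean a compact metric space $X$ with a homeomorphism $T$. For a tuple $\bU=(U_1,\dots,U_d)$ of subsets of $X$ and $p=(p_1,\dots,p_d)\in\Z[x]^d$, the associated \emph{return-time set} is
\[
R_p(\bU)=\big\{n\in\Z:\ T^{-p_1(n)}U_1\cap\dots\cap T^{-p_d(n)}U_d\neq\emptyset\big\}.
\]
We call $p$ \emph{essentially distinct} if no difference $p_i-p_j$ with $i\ne j$ is constant. Images and interiors of tuples, such as $\pi\bU$ and $(\pi\bU)^\circ$, are taken coordinatewise.

When $X$ is minimal and the $U_i$ are open, these sets are governed by the maximal $k$-step pronilfactors $\pi_k\colon X\to X_k$, $k\in\N\cup\{\infty\}$. Glasner, Huang, Shao, Weiss, and Ye \cite{GHSWY} showed that recurrence along linear tuples lifts from $X_\infty$ to $X$. Qiu \cite{Qiu} and Huang, Shao, and Ye \cite{HSY} treated polynomial tuples, and Ye and Yu \cite{YY} replaced $X_\infty$ by a factor of finite step depending on $p$. The subject of this paper is how large that step has to be.

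\subsection{The main result}

Let us say that \emph{step $k$ suffices for $p$} if, for every minimal system $(X,T)$ and all nonempty open $U_1,\dots,U_d\subseteq X$, the set
\[
R_p\big((\pi_k\bU)^\circ\big)\setminus R_p(\bU)
\]
is not piecewise syndetic. Our starting point is the structure theorem of Glasscock, Koutsogiannis, Le, Moreira, Richter, and Robertson.

\begin{theorem}[{\cite[Theorem A]{GKLMRR}}]\label{thm:source}
Step $\infty$ suffices for every essentially distinct $p\in\Z[x]^d$.
\end{theorem}

These authors asked whether a finite step suffices. Kousek \cite[Theorem A]{Kousek} proved that it does: one may take one more than the Host--Kra complexity of $p$. The general bound on that complexity used in \cite{Kousek} depends on the degrees of the polynomials. We show that the degrees play no role, and that arithmetic progressions are the worst case.

\begin{maintheorem}\label{thm:A}
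Let $d\ge2$, let $(X,T)$ be a minimal system, and let $\pi\colon X\to X_{d-1}$ be the map to its maximal $(d-1)$-step pronilfactor. For all nonempty open $U_1,\dots,U_d\subseteq X$ and every essentially distinct $p\in\Z[x]^d$, the set
\[
R_p\big((\pi U_1)^\circ,\dots,(\pi U_d)^\circ\big)\setminus R_p(U_1,\dots,U_d)
\]
is not piecewise syndetic. For every $d\geq 2$, step $d-2$ does not suffice for $p=(0,x,\dots,(d-1)x)$.
\end{maintheorem}

Here $X_0$ is the one-point system. Theorem~\ref{thm:A} rests on the following result in ergodic theory, in which $Z_k$ is the Host--Kra factor of order $k$.

\begin{maintheorem}\label{thm:B}
Let $\ell\ge2$ and let $p_1,\dots,p_\ell\in\Z[x]$ be non-constant and essentially distinct. Let $(X,\mu,T)$ be an invertible ergodic measure preserving system and $f_1,\dots,f_\ell\in L^\infty(\mu)$. If $\E(f_j\mid Z_{\ell-1})=0$ for some $j$, then
\[
\lim_{N-M\to\infty}\frac1{N-M}\sum_{n=M}^{N-1}T^{p_1(n)}f_1\cdots T^{p_\ell(n)}f_\ell=0\qquad\text{in }L^2(\mu).
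\]
\end{maintheorem}

This bound is a conjecture that originates with Bergelson, Leibman, and Lesigne \cite{BLL}; see the problem list \cite{Fr16} and also \cite{Kuca}. It was known for linear polynomials \cite{HK05,Ziegler} and for $\ell\le3$ \cite{Fr08}. Leibman \cite{Lei10} and Kuca \cite{Kuca} described the complexity for further classes of nilsystems and polynomials. To our knowledge the conjecture was open in general, even for unipotent affine maps of tori.

The proof has two parts. The first is an elementary fact: an identity $\sum_{i=1}^dQ_i(x+p_i(y))=0$ forces $\deg Q_i\le d-2$. The second converts this into a statement about the orbit of the diagonal in an arbitrary nilsystem, using Galois conjugates of the translating element.

\subsection{Applications and complements}

Theorem~\ref{thm:B} also gives a degree-free form of the lifting theorem of Ye and Yu.

\begin{corollary}\label{cor:lift}
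Let $d\ge3$, let $p\in\Z[x]^d$ be essentially distinct, and let $U_1,\dots,U_d$ be nonempty open subsets of a minimal system. If $R_p((\pi_{d-2}\bU)^\circ)\ne\emptyset$, then $R_p(\bU)$ is syndetic.
\end{corollary}

Particular tuples may need a step smaller than $d-1$. The next theorem characterizes the steps that suffice. For bounded functions on a measure preserving system, put
\[
I_p(f_1,\dots,f_d;n)=\int T^{p_1(n)}f_1\cdots T^{p_d(n)}f_d\,d\mu .
\]
A bounded sequence is \emph{null} if the averages of its modulus over intervals tend to $0$ as the lengths of the intervals tend to infinity.

\begin{maintheorem}\label{thm:C}
Let $d\ge2$, $k\in\N$, and let $p\in\Z[x]^d$ be essentially distinct. The following are equivalent.
\begin{itemize}
\item[(i)] Step $k$ suffices for $p$.
\item[(ii)] In every ergodic system, $I_p(f_1,\dots,f_d;\cdot)$ is null whenever $\E(f_j\mid Z_k)=0$ for some $j$.
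\end{itemize}
\end{maintheorem}

The implication (ii)$\Rightarrow$(i) is in essence Kousek's argument, and we include a short version of it. The converse shows that nothing is lost in this passage through ergodic theory.

Two further strengthenings of Theorem~\ref{thm:source} are asked about in \cite[Sections 5.2 and 5.4]{GKLMRR}: removing the interiors, and showing that the exceptional set has zero upper Banach density. Both are false.

\begin{maintheorem}\label{thm:D}
\begin{itemize}
\item[(i)] Let $p=(0,x)$ and $\varepsilon>0$. There are a minimal system and open sets $U_1,U_2$ with $R_p((\pi_\infty\bU)^\circ)=\Z$ and $|R_p(\bU)\cap[-N,N]|\le\varepsilon N$ for all $N\in\N$.
\item[(ii)] Let $p=(0,x,2x)$. There are a minimal system and clopen sets $U_1,U_2,U_3$ with $R_p(\pi_\infty\bU)=\Z$ and $R_p(\bU)=\emptyset$.
\end{itemize}
\end{maintheorem}

\subsection{Outline}

Section~\ref{sec:prelim} states the results we quote. Theorem~\ref{thm:B} is proved in Section~\ref{sec:complexity}. Theorems~\ref{thm:A} and~\ref{thm:C} and Corollary~\ref{cor:lift} are proved in Section~\ref{sec:structure}. Section~\ref{sec:further} contains the examples for Theorem~\ref{thm:D} and two questions.

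\section{Preliminaries}\label{sec:prelim}

\subsection{Large subsets of the integers}

A subset of $\Z$ is \emph{syndetic} if it has bounded gaps, \emph{thick} if it contains arbitrarily long intervals, and \emph{piecewise syndetic} if it is the intersection of a syndetic set with a thick set. By Brown's lemma, a union of two sets that are not piecewise syndetic is not piecewise syndetic. Removing such a set from a syndetic set leaves a syndetic set \cite[Lemma 2.2]{GKLMRR}. We use \cite[Lemma 2.1]{GKLMRR} in the form given in \cite{Kousek}.

\begin{lemma}\label{lem:ps}
Let $B\subseteq A\subseteq\Z$. If $\bigcap_{m\in F}(B-m)$ is syndetic for every finite $F\subseteq A$, then $A\setminus B$ is not piecewise syndetic.
\end{lemma}

We write $\UC$ for the limit of averages over intervals whose lengths tend to infinity. If the averages of a non-negative sequence over all long intervals are bounded away from $0$, then the sequence is positive on a syndetic set.

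\subsection{Pronilfactors and polynomial averages}

We refer to \cite{Auslander,HK18} for the following. A factor map between minimal systems sends nonempty open sets to sets with nonempty interior, and it is open if the systems are distal. The factor $X_k$ contains every $k$-step nilsystem factor of $X$. The factor $X_\infty$ is distal and is an inverse limit of minimal nilsystems.

All measure preserving systems below are invertible. For an ergodic system, $Z_k$ is an inverse limit of ergodic $k$-step nilsystems and contains every $k$-step nilsystem factor \cite{HK05}. If $k\geq 1$ and $\E(f\mid Z_{k+1})=0$, then $\E(f\otimes\bar f\mid Z_k)=0$ in almost every ergodic component of the product system; see \cite[Section 4]{BHK} or \cite[Section 2]{Kousek}.

\begin{theorem}[\cite{HK05b,Lei05}]\label{thm:HKL}
In an ergodic system, $\UC\prod_{i=1}^\ell T^{p_i(n)}f_i$ exists in $L^2$ for all $p_i\in\Z[x]$ and $f_i\in L^\infty$. If the $p_i$ are non-constant and essentially distinct, there is $K\in\N$ such that the limit vanishes whenever $\E(f_j\mid Z_K)=0$ for some $j$.
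\end{theorem}

Together with the theorem of Bergelson and Leibman \cite{BL}, this gives, in any ergodic system,
\begin{equation}\label{eq:BL}
\UC\ \mu\Big(\bigcap_{i}T^{-q_i(n)}W\Big)>0
\end{equation}
for every set $W$ of positive measure and every finite family $q_i\in\Z[x]$ with $q_i(0)=0$.

\subsection{Nilsystems}\label{sec:nil}

Let $L$ be a connected, simply connected nilpotent Lie group with Lie algebra $\fl$ and lattice $\Gamma$. Write $o$ for the identity coset of $L/\Gamma$, and $\bo$ for that of any power of $L/\Gamma$. We recall some facts from \cite[Chapter 5]{CG}. The $\Q$-span $\fl_\Q$ of $\log\Gamma$ is a rational form of $\fl$, and every element of $\exp\fl_\Q$ has a positive power in $\Gamma$. A connected subgroup $H$ is \emph{rational} if its Lie algebra $\fh$ has a basis in $\fl_\Q$. This happens exactly when $Ho$ is closed.

We will use the following observation repeatedly. If $H$ is connected, $w\in L/\Gamma$, and $Y\in\fl$, then
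\begin{equation}\label{eq:tangent}
\exp(sY)w\in Hw\ \text{ for all }s\in\R\quad\Longrightarrow\quad Y\in\fh .
\end{equation}
Indeed, the stabilizer of $w$ is countable, so two of the elements $\exp(sY)$ lie in the same right coset of $H$.

\begin{theorem}[{Leibman \cite{Lei05b}}]\label{thm:equi}
Let $g\colon\Z^m\to L$ be a polynomial map. There is a subgroup $\Lambda\le\Z^m$ of finite index such that, for each coset $c+\Lambda$, the points $g(n)o$, $n\in c+\Lambda$, lie in a closed orbit of a connected subgroup of $L$ and are well distributed with respect to its invariant probability measure.
\end{theorem}

An ergodic nilsystem is minimal and uniquely ergodic. By \cite{Lei05a}, every such system $(X,\mu,T)$ can be realized as
\[
X=\overline{\{a^no:n\in\Z\}}\subseteq L/\Gamma,\qquad Tx=ax,\qquad a=\exp A,
\]
with $L$ and $\Gamma$ as above. Let $r$ be the number of connected components of $X$, and let $C$ be the one containing $o$. Then $C=Go$ for a rational subgroup $G$ normalized by $a$. Moreover, $\{a^{Mn}o:n\in\Z\}$ is a dense subset of $C$ for every positive multiple $M$ of $r$.

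Let $\fg$ be the Lie algebra of $G$. It is invariant under $D=\ad A$. Define
\[
\fg_1=\fg,\qquad \fg_{s+1}=[\fg,\fg_s]+D\fg_s,\qquad G_s=\exp\fg_s .
\]
For $s\ge2$, the group $G_s$ is the $s$-th term of the lower central series of $\langle G,a\rangle$. Consequently \cite{HK18}, for $k\geq1$ both $X_k$ and $Z_k$ are the space of $G_{k+1}$-orbits in $X$. These orbits are compact, and the conditional measures of $\mu$ on them are the invariant ones, which have full support.

\section{A degree-free bound on complexity}\label{sec:complexity}

\subsection{Polynomial relations}

The link between complexity and identities of the following kind is due to Bergelson, Leibman, and Lesigne \cite{BLL}, and was developed by Kuca \cite{Kuca}.

\begin{proposition}\label{prop:relations}
Let $d\ge2$ and let $p_1,\dots,p_d\in\C[y]$ have non-constant pairwise differences. If $Q_1,\dots,Q_d$ are polynomials such that $\sum_{i=1}^dQ_i(x+p_i(y))$ is constant, then $\deg Q_i\le d-2$ for every $i$.
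\end{proposition}

We prove this by bounding the order of vanishing of a generating series. For an integer $m\ge0$, give the monomial $\lambda^cy^j$ the \emph{$m$-weight} $mc-j$. Suppose that $F\in\C[y][[\lambda]]$ is nonzero and that the $m$-weights of its monomials have a least value $v$. The terms of weight $v$ add up to $y^{-v}\phi(\lambda y^m)$ for a nonzero $\phi\in\C[[z]]$, which we call the \emph{$m$-initial series} of $F$. Since $F$ has no negative powers of $y$,
\begin{equation}\label{eq:nonneg}
m\ord\phi\ge v,
\end{equation}
where $\ord$ is the order of vanishing at $0$. Note that if $\deg p\le m$, then every monomial of $e^{\lambda p(y)}$ has non-negative $m$-weight.

\begin{lemma}\label{lem:initial}
Let $n\geq1$, and let $p_1,\dots,p_n\in\C[y]$ have degree at most $m$ and non-constant pairwise differences. Let $w_1,\dots,w_n\in\C[\lambda]$ be nonzero, and put $b=\min_i\ord w_i$. Then
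\[
F=\sum_{i=1}^nw_i(\lambda)e^{\lambda p_i(y)}
\]
is nonzero, and its $m$-initial series $\phi$ satisfies $\ord\phi\le b+n-1$.
\end{lemma}

\begin{proof}
We induct on $m$. If $m=0$, then $n=1$ and $F$ is a series in $\lambda$ of order $b$, so the claim holds.

Let $m\ge1$. Group the indices $i$ according to the coefficient $\alpha$ of $y^m$ in $p_i$. This gives
\[
F=\sum_\alpha e^{\alpha\lambda y^m}F_\alpha,
\]
where each $F_\alpha$ is a sum of the same type, built from polynomials of degree at most $m-1$. Let $n_\alpha$ be its number of summands and $b_\alpha$ the least order of their coefficients $w_i$. By induction $F_\alpha\neq0$. Let $v_\alpha$ be its least $m$-weight and $\phi_\alpha$ its $m$-initial series. Clearly $v_\alpha\ge mb_\alpha$.

Also by induction, $F_\alpha$ contains a monomial $\lambda^cy^j$ of least $(m-1)$-weight with $c\le b_\alpha+n_\alpha-1$. The $m$-weight of a monomial is its $(m-1)$-weight plus its exponent of $\lambda$. Hence every monomial of $F_\alpha$ whose exponent of $\lambda$ exceeds $c$ has larger $m$-weight than $\lambda^cy^j$. It follows that $\phi_\alpha$ is a polynomial, with
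\begin{equation}\label{eq:deg}
\deg\phi_\alpha\le b_\alpha+n_\alpha-1 .
\end{equation}

Put $v=\min_\alpha v_\alpha$, $\kappa=\lceil v/m\rceil$, and $J=\{\alpha:v_\alpha=v\}$. By \eqref{eq:nonneg}, $z^\kappa$ divides every $\phi_\alpha$. The series $e^{\alpha\lambda y^m}$ is homogeneous of weight $0$, so the part of $F$ of weight $v$ is $y^{-v}\phi(\lambda y^m)$, where
\[
\phi(z)=\sum_{\alpha\in J}\phi_\alpha(z)e^{\alpha z}.
\]
The numbers $\alpha$ are distinct, so $\phi\ne0$. Thus $F\neq0$ and $\phi$ is its $m$-initial series.

By \eqref{eq:deg}, the function $z^{-\kappa}\phi(z)$ solves a linear differential equation with constant coefficients of order $\sum_{\alpha\in J}(b_\alpha+n_\alpha-\kappa)$. A nonzero solution vanishes at $0$ to less than that order. Therefore
\begin{equation}\label{eq:ord}
\ord\phi\le\kappa-1+\sum_{\alpha\in J}(b_\alpha+n_\alpha-\kappa).
\end{equation}
For $\alpha\in J$ we have $b_\alpha\le v/m\le\kappa$, so the corresponding summand is at most $n_\alpha$.

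Choose $\beta$ with $b_\beta=b$. If $\beta\in J$, then \eqref{eq:ord} gives
\[
\ord\phi\le b+n_\beta-1+\sum_{\alpha\ne\beta}n_\alpha=b+n-1.
\]
If $\beta\notin J$, then the sum in \eqref{eq:ord} is at most $n-n_\beta$, while $\kappa\le\deg\phi_\beta\le b+n_\beta-1$. So $\ord\phi\le b+n-1$ in this case too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relations}]
After changing $Q_1$ by a constant, we may assume that the sum is $0$. We may also assume that some $Q_i$ is nonzero. Let $s=\max_i\deg Q_i$ and write $Q_i(u)=w_i(\partial_u)\,u^s/s!$ with $w_i\in\C[\lambda]$ of degree at most $s$. Then $w_i(0)\neq0$ for some $i$. Write $\sum_iw_i(\lambda)e^{\lambda p_i(y)}=\sum_cF_c(y)\lambda^c$. By Taylor's formula,
\[
0=\sum_iQ_i(x+p_i(y))=\sum_{c=0}^sF_c(y)\frac{x^{s-c}}{(s-c)!},
\]
so $F_0=\dots=F_s=0$. Lemma~\ref{lem:initial}, applied to the nonzero $w_i$ with $b=0$, shows that $F_c\ne0$ for some $c\le d-1$. Hence $s\le d-2$.
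\end{proof}

\subsection{The orbit of the diagonal}

In this subsection and the next, $(X,\mu,T)$ is an ergodic nilsystem, presented as in Section~\ref{sec:nil}. For $q\in\Z[x]^d$ and $n\in\Z$, let
\[
\Delta_q(n)=\big\{(T^{q_1(n)}x,\dots,T^{q_d(n)}x):x\in C\big\}\subseteq(L/\Gamma)^d .
\]
Logarithmic derivatives of interpolated polynomial orbits, which appear in the next proof, were used by Ouyang, Qiu, and Ye \cite{OQY} to show that the orbit closure of the diagonal is connected.

\begin{lemma}\label{lem:generators}
Let $H\le L^d$ be a rational subgroup, with Lie algebra $\fh$, such that $\Delta_q(n)\subseteq H\bo$ for all $n\in\Z$. Then, for all $Y\in\fg$ and $t\in\R$,
\begin{align}
\big(e^{q_i(t)D}Y\big)_{i=1}^d&\in\fh,\label{eq:gen1}\\
\big(q_i'(t)\,e^{q_i(t)D}Y\big)_{i=1}^d&\in\fh.\label{eq:gen2}
\end{align}
\end{lemma}

\begin{proof}
Put $g(n)=(a^{q_i(n)})_i$. For $Y\in\fg$ and $s\in\R$, the point $(a^{q_i(n)}\exp(sY)o)_i$ lies in $H\bo=Hg(n)\bo$. By \eqref{eq:tangent}, this gives \eqref{eq:gen1} for $t=n\in\Z$. Since $D$ is nilpotent, the expression in \eqref{eq:gen1} is polynomial in $t$, so \eqref{eq:gen1} holds for all real $t$.

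For \eqref{eq:gen2} we complexify. Let $\fy$ be the space of all $Y\in\fg_\C$ such that the vector in \eqref{eq:gen2} lies in $\fh_\C$ for every real $t$. Differentiating \eqref{eq:gen1} shows that $D\fg_\C\subseteq\fy$. Taking brackets with \eqref{eq:gen1} shows that $\fy$ is an ideal of $\fg_\C$. We must prove that $\fy=\fg_\C$.

Every field automorphism $\sigma$ of $\C$ acts on $\fl_\C=\fl_\Q\otimes\C$ through the second factor. The Baker--Campbell--Hausdorff formula has rational coefficients, so $\sigma$ also acts as a group automorphism of $L_\C=\exp\fl_\C$. It fixes $\Gamma$ pointwise and preserves the complexification of every rational subgroup.

\medskip\noindent\emph{Step 1: $A^\sigma-A\in\fy$ for every $\sigma$.}
Since $a^ro\in Go$, there is $\gamma\in\Gamma\cap Ga^r$. As $\fg$ is an ideal of $\fg+\R A$, we have $rA\in\log\gamma+\fg$. Hence $A^\sigma-A\in\fg_\C$.

Since $g(n)\bo\in H\bo$, we can write $g(n)=h\gamma'$ with $h\in H$ and $\gamma'\in\Gamma^d$. Then $g(n)^\sigma g(n)^{-1}=h^\sigma h^{-1}\in H_\C$. In other words, the curve
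\[
u(t)=\big(\exp(q_i(t)A^\sigma)\exp(-q_i(t)A)\big)_{i=1}^d
\]
lies in $H_\C$ at integer times. Because $\log u(t)$ is polynomial in $t$, it lies in $H_\C$ at all real times. Consequently
\[
u(t)^{-1}u'(t)=\big(q_i'(t)\,e^{q_i(t)D}(A^\sigma-A)\big)_{i=1}^d\in\fh_\C .
\]

\medskip\noindent\emph{Step 2: these differences generate $\fg_\C$.}
Let $\fv$ be the smallest $D$-invariant complex subalgebra of $\fl_\C$ containing every $A^\sigma-A$. By Step 1, $\fv\subseteq\fy$.

We can also describe $\fv$ as the smallest subalgebra that contains every $A^\sigma-A^\tau$ and is invariant under every $\ad A^\sigma$. So $\fv$ is stable under all automorphisms of $\C$. Its reduced echelon basis, with respect to a basis of $\fl_\Q$, is therefore fixed by all of them. The fixed field of $\operatorname{Aut}(\C)$ is $\Q$, so $\fv$ is defined over $\Q$. Let $V=\exp(\fv\cap\fl)$, a rational subgroup of $L$.

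The class of $A$ in $\fl_\C/\fv$ is fixed by every $\sigma$, so $A\in A_0+\fv$ for some $A_0\in\fl_\Q$. Since $A$ normalizes $\fv$, we get $a^n\in V\exp(nA_0)$ for all $n\in\Z$. Choose a positive multiple $M$ of $r$ with $\exp(MA_0)\in\Gamma$. Then the closed set $Vo$ contains every $a^{Mn}o$, and hence contains $C=Go$. By \eqref{eq:tangent}, $\fg\subseteq\fv\subseteq\fy$.
\end{proof}

The next proof takes commutators of elements that vanish on complementary sets of coordinates. This is a standard device; see \cite{Liu} for a recent use.

\begin{proposition}\label{prop:diagonal}
In the setting of Lemma~\ref{lem:generators}, suppose that $d\ge2$ and that $q$ is essentially distinct. Then $(G_{d-1})^d\subseteq H$.
\end{proposition}

\begin{proof}
Fix a coordinate $j$. For nonempty $S\subseteq\{1,\dots,d\}\setminus\{j\}$, let
\[
\fa_S=\big\{Y_j:\ (Y_1,\dots,Y_d)\in\fh,\ Y_i=0\text{ for all }i\in S\big\}.
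\]
It is enough to prove that $\fg_{|S|}\subseteq\fa_S$ for all such $S$, since we can then take $|S|=d-1$. Write $s=|S|$.

We first show that $D^{s-1}\fg\subseteq\fa_S$. Let $I=S\cup\{j\}$, and let $(\xi_i)_{i\in I}$ be linear functionals on $\fl$ such that $\sum_{i\in I}\xi_i(Y_i)=0$ for all $(Y_1,\dots,Y_d)\in\fh$. Given $Y\in\fg$, define polynomials
\[
Q_i(u)=\int_0^u\xi_i(e^{vD}Y)\,dv,\qquad i\in I.
\]
By \eqref{eq:gen1} and \eqref{eq:gen2}, applied to $e^{xD}Y\in\fg$, both partial derivatives of $\sum_{i\in I}Q_i(x+q_i(t))$ vanish. Proposition~\ref{prop:relations} gives $\deg Q_j\le s-1$, and so $\xi_j(D^{s-1}Y)=Q_j^{(s)}(0)=0$. By duality, the vector with entry $D^{s-1}Y$ at $j$ and entry $0$ on $S$ belongs to the projection of $\fh$ to $\fl^I$. That is, $D^{s-1}Y\in\fa_S$.

Since $D$ is a derivation, induction on $s$ shows that
\[
\fg_s\subseteq D^{s-1}\fg+\sum_{0<c<s}[\fg_c,\fg_{s-c}].
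\]
We now prove $\fg_s\subseteq\fa_S$, again by induction on $s$. The first summand has been dealt with. For $0<c<s$, partition $S$ into sets $S'$ and $S''$ of sizes $c$ and $s-c$. Then
\[
[\fg_c,\fg_{s-c}]\subseteq[\fa_{S'},\fa_{S''}]\subseteq\fa_S,
\]
because $\fh$ is a Lie algebra.
\end{proof}

\subsection{Limits of correlation sequences}

The following consequence of Theorem~\ref{thm:equi} is needed with $e=1$ for Theorem~\ref{thm:B} and with $e=2$ for Theorem~\ref{thm:C}.

\begin{lemma}\label{lem:limit}
Let $p\in\Z[x]^d$ and $e\in\{1,2\}$. There are a positive multiple $M$ of $r$ and a finite family $\mathcal H$ of rational subgroups of $L^{de}$ with the following properties.
\begin{itemize}
\item[(a)] For each $H\in\mathcal H$ there is $m\in\Z$ such that, with $q_i(n)=p_i(Mn+m)-p_i(m)$, we have $\Delta_q(n)^e\subseteq H\bo$ for all $n\in\Z$.
\item[(b)] Let $k\geq1$, and suppose that every $H\in\mathcal H$ contains $(G_{k+1})^d\times\{1\}^{d(e-1)}$. Let $f_1,\dots,f_d\in L^\infty(\mu)$, with $\E(f_j\mid Z_k)=0$ for some $j$, and put $I(n)=I_p(f_1,\dots,f_d;n)$. Then $\UC I(n)=0$ if $e=1$, and $\UC|I(n)|^2=0$ if $e=2$.
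\end{itemize}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:equi} to the polynomial map
\[
g(n,v_1,\dots,v_e)=\big(a^{p_i(n)+v_l}\big)_{1\le i\le d,\ 1\le l\le e}\in L^{de}.
\]
Choose $M\in r\N$ with $M\Z^{1+e}\subseteq\Lambda$, and fix a representative $c$ of each coset of $\Lambda$. The closed orbit attached to $c+\Lambda$ contains $g(c)\bo$, so it equals $g(c)H_c\bo$ for a rational subgroup $H_c$. Let $\mathcal H$ consist of these subgroups. If $m$ is the first coordinate of $c$, then $H_c\bo$ contains all the points $(a^{q_i(n)+Mv_l}o)_{i,l}$. The points $a^{Mv}o$ are dense in $C$, which gives (a).

Let $\nu$ be the average over $c$ of the invariant probability measures on the orbits $g(c)H_c\bo$. Then $g(\cdot)\bo$ is well distributed with respect to $\nu$. Average first over $v_1,\dots,v_e$ and use the unique ergodicity of $X$. For continuous functions $f_{i,l}$ on $X$ we obtain
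\begin{equation}\label{eq:limit}
\UC\ \prod_{l=1}^eI_p(f_{1,l},\dots,f_{d,l};n)=\int\bigotimes_{i,l}f_{i,l}\,d\nu .
\end{equation}
In particular, every marginal of $\nu$ is $\mu$. So \eqref{eq:limit} extends to bounded measurable functions by approximation in $L^1$.

Assume the hypothesis of (b). Since $a$ normalizes $G_{k+1}$, the measure $\nu$ is invariant under $G_{k+1}$ acting on the coordinate $(j,1)$ alone. As a functional of $f_{j,1}$, the right side of \eqref{eq:limit} is therefore integration against a bounded $G_{k+1}$-invariant function. Such a function is measurable with respect to $Z_k$. Taking $f_{i,1}=f_i$, and $f_{i,2}=\bar f_i$ if $e=2$, we get (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Put $p_0=0$, $d=\ell+1$, and $p=(p_0,\dots,p_\ell)$. This tuple is essentially distinct. The $L^2$ limit exists by Theorem~\ref{thm:HKL}, so it is enough to show that
\begin{equation}\label{eq:weak}
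\UC I_p(f_0,\dots,f_\ell;n)=0\qquad\text{for every }f_0\in L^\infty(\mu).
\end{equation}

By Theorem~\ref{thm:HKL}, for large $K$ we may replace $f_1,\dots,f_\ell$, and then $f_0$, by their conditional expectations on $Z_K$. These are approximated in $L^2$ by conditional expectations on a nilsystem factor $Y$, and this approximates $I_p$ uniformly in $n$. The function $\E(f_j\mid Y)$ is orthogonal to $Z_{\ell-1}(Y)$, because that factor is contained in $Z_{\ell-1}(X)$. So we may assume that $X$ is an ergodic nilsystem.

Apply Lemma~\ref{lem:limit} with $e=1$. The tuples $q$ in part (a) are essentially distinct. By Proposition~\ref{prop:diagonal}, every $H\in\mathcal H$ contains $(G_\ell)^d$. Part (b), with $k=\ell-1$, now gives \eqref{eq:weak}. \qed

\medskip
The second part of the next corollary follows from the first by a standard product argument, as in \cite{BHK,Kousek}.

\begin{corollary}\label{cor:null}
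Let $p\in\Z[x]^d$ be essentially distinct, let $f_1,\dots,f_d$ be bounded functions on an ergodic system, and put $I(n)=I_p(f_1,\dots,f_d;n)$.
\begin{itemize}
\item[(a)] If $d\ge3$ and $\E(f_j\mid Z_{d-2})=0$ for some $j$, then $\UC I(n)=0$.
\item[(b)] If $d\ge2$ and $\E(f_j\mid Z_{d-1})=0$ for some $j$, then $I$ is null.
\end{itemize}
\end{corollary}

\begin{proof}
For (a), pick $i\ne j$ and subtract $p_i$ from every polynomial. This does not change $I$, and Theorem~\ref{thm:B} applies to the other $d-1$ polynomials.

For (b) with $d\ge3$, note that $|I(n)|^2$ is the correlation sequence of the functions $f_i\otimes\bar f_i$ in the product system. Part (a) applies in almost every ergodic component of that system. Dominated convergence, along any sequence of intervals of growing length, gives $\UC|I(n)|^2=0$.

If $d=2$, then $I(n)=\int_\T e^{2\pi i q(n)s}\,d\eta(s)$, where $q=p_1-p_2$ and $\eta$ is a complex spectral measure. It has no atoms, because $f_j$ is orthogonal to all eigenfunctions. By Weyl's theorem, $\UC e^{2\pi iq(n)(s-t)}=0$ unless $s-t$ is rational. Such pairs form an $|\eta|\times|\eta|$-null set, so again $\UC|I(n)|^2=0$.
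\end{proof}

\section{The structure theorem with optimal step}\label{sec:structure}

\subsection{From correlation sequences to return times}\label{sec:transfer}

\begin{proof}[Proof of Theorem~\ref{thm:C}, (ii)$\Rightarrow$(i)]
Let $(X,T)$ be minimal and let $U_1,\dots,U_d$ be nonempty and open. Let $\rho\colon X_\infty\to X_k$ be the factor map, which is open, and put $V_i=(\pi_\infty U_i)^\circ$.

The image of every nonempty open subset of $U_i$ has interior, so $V_i$ is dense in $\pi_\infty U_i$. Hence $\rho V_i$ is a dense open subset of $(\pi_kU_i)^\circ$. Passing to dense open subsets does not affect whether finitely many open sets intersect. Thus
\[
R_p\big((\pi_k\bU)^\circ\big)=R_p(\rho\bV).
\]
By Theorem~\ref{thm:source} and Brown's lemma, it remains to show that $R_p(\rho\bV)\setminus R_p(\bV)$ is not piecewise syndetic. We verify the hypothesis of Lemma~\ref{lem:ps}.

Fix a finite nonempty set $F\subseteq R_p(\rho\bV)$. For each $m\in F$, choose points $z_{m,i}\in V_i$ such that $T^{-p_i(m)}\rho(z_{m,i})$ does not depend on $i$. There are a nilsystem factor $\psi\colon X_\infty\to Y$ and open sets $O_i\subseteq Y$ with
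\[
z_{m,i}\in\psi^{-1}O_i\subseteq V_i\qquad\text{for all }m\in F\text{ and all }i.
\]
Let $\theta\colon Y\to Y_k$ be the factor map. The map $\theta\psi$ factors through $\rho$, by the maximality of $X_k$. Therefore $F\subseteq R_p(\theta\bO)$.

Let $\mu$ be the invariant measure on $Y$, and let $h_i=\E(1_{O_i}\mid Y_k)$. The conditional measures have full support on the fibres, so $h_i>0$ on the open set $\theta^{-1}\theta O_i$. Since $\mu$ has full support, there is $\delta>0$ such that each of the sets
\[
W_m=\big\{y\in Y:\ h_i(T^{p_i(m)}y)>\delta\text{ for all }i\big\},\qquad m\in F,
\]
has positive measure. By ergodicity, there are integers $t_m$ such that $W=\bigcap_{m\in F}T^{-t_m}W_m$ has positive measure. Put $q_{m,i}(n)=p_i(n+m)-p_i(m)$. For every $m\in F$ and $n\in\Z$,
\[
I_p(h_1,\dots,h_d;n+m)\ \ge\ \delta^d\mu\Big(\bigcap_iT^{-q_{m,i}(n)}W_m\Big)\ \ge\ \delta^d\mu\Big(\bigcap_{m'\in F}\bigcap_iT^{-q_{m',i}(n)}W\Big).
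\]
The last expression does not depend on $m$, and it has positive $\UC$ by \eqref{eq:BL}. By (ii) and multilinearity, the sequence
\begin{equation}\label{eq:difference}
I_p(1_{O_1},\dots,1_{O_d};n)-I_p(h_1,\dots,h_d;n)
\end{equation}
is null. So the averages of $\min_{m\in F}I_p(1_{O_1},\dots,1_{O_d};n+m)$ over long intervals are bounded away from $0$. This minimum is then positive on a syndetic set, and that set is contained in $\bigcap_{m\in F}(R_p(\bV)-m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lift}]
Run the preceding argument with $k=d-2$ and with $F$ a single point. In that case we only need the $\UC$ of \eqref{eq:difference} to vanish, which it does by Corollary~\ref{cor:null}(a). Thus $R_p(\bV)$ is syndetic, and by Theorem~\ref{thm:source} so is $R_p(\bU)$.
\end{proof}

\subsection{From return times to correlation sequences}

\begin{proof}[Proof of Theorem~\ref{thm:C}, (i)$\Rightarrow$(ii)]
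By Corollary~\ref{cor:null}(b), we may replace the functions by their conditional expectations on $Z_{d-1}$. Approximating as in the proof of Theorem~\ref{thm:B}, we reduce to an ergodic nilsystem $X$, presented as in Section~\ref{sec:nil}.

Apply Lemma~\ref{lem:limit} with $e=2$. Fix $H\in\mathcal H$, with $m$ and $q$ as in part (a). By part (b), it is enough to show that $H$ contains $(G_{k+1})^d\times\{1\}^d$. By \eqref{eq:tangent}, this will follow once we know that
\begin{equation}\label{eq:point}
(u_1o,\dots,u_do,o,\dots,o)\in H\bo\qquad\text{for all }u_1,\dots,u_d\in G_{k+1}.
\end{equation}

Let $O_i\subseteq C$ be an open neighbourhood of $u_io$, and $O\subseteq C$ an open neighbourhood of $o$. The map $\pi_k$ is open and $\pi_k(u_io)=\pi_k(o)$. After shrinking $O$, we may assume that $\pi_kO\subseteq\pi_kO_i$ for all $i$. Put $U_i=T^{p_i(m)}O_i$.

The set $S=R_q(O,\dots,O)$ is syndetic by \eqref{eq:BL}, and $MS+m\subseteq R_p(\pi_k\bU)$. By (i), some $n\in S$ satisfies $Mn+m\in R_p(\bU)$. For this $n$ there are $x,x'\in X$ with
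\[
T^{q_i(n)}x\in O_i\quad\text{and}\quad T^{q_i(n)}x'\in O\qquad\text{for all }i.
\]
Since $r$ divides $q_i(n)$, both $x$ and $x'$ lie in $C$. Therefore $\Delta_q(n)^2\subseteq H\bo$ meets $O_1\times\dots\times O_d\times O^d$. The neighbourhoods can be taken arbitrarily small and $H\bo$ is closed, so \eqref{eq:point} holds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Step $d-1$ suffices, by Corollary~\ref{cor:null}(b) and Theorem~\ref{thm:C}.

For optimality, let $p=(0,x,\dots,sx)$ with $s=d-1$, and let $\alpha$ be irrational. If $d=2$, take $U_1=U_2$ to be a short arc in the rotation of $\T$ by $\alpha$. The complement of $R_p(\bU)$ is syndetic, so step $0$ does not suffice.

If $d\ge3$, we use the usual skew product, whose case $s=2$ is the example in \cite[Proposition 5.1]{GKLMRR}. Let
\[
T(x_1,\dots,x_s)=(x_1+\alpha,\ x_2+x_1,\ \dots,\ x_s+x_{s-1})
\]
on $\T^s$. This is an ergodic nilsystem, and $Z_{s-1}$ is given by the first $s-1$ coordinates. The functions
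\[
f_l(x)=\exp\Big(2\pi i(-1)^{s-l}\binom sl x_s\Big),\qquad 0\le l\le s,
\]
are orthogonal to $Z_{s-1}$. The last coordinate of $T^nx$ is a polynomial in $n$ of degree $s$ with leading coefficient $\alpha/s!$. Taking its $s$-th difference with step $n$ gives $I_p(f_0,\dots,f_s;n)=e^{2\pi in^s\alpha}$. This sequence is not null, so by Theorem~\ref{thm:C} step $s-1=d-2$ does not suffice. \qed

\section{Further discussion and open questions}\label{sec:further}

Both examples below are extensions of an odometer $\Omega=\prod_{j\ge1}\Z/N_j\Z$, where the $N_j$ are pairwise coprime and the map adds $1$ to each coordinate. In both, $X_k=\Omega$ for every $k\geq1$. They therefore apply to Theorem~\ref{thm:A} as well as to Theorem~\ref{thm:source}.

\subsection{The density of the exceptional set}

\begin{proof}[Proof of Theorem~\ref{thm:D}(i)]
Let $c_1,c_2,\dots$ enumerate $\Z$. Choose distinct primes $m_j\ge\max(11,|c_j|)$ with $\sum_j18/m_j<\varepsilon$, and let $N_j=m_j^2$.

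Let $(Y,S)$ be an infinite, minimal, weakly mixing system, and let $X=\Omega\times Y$. This system is minimal, because $Y$ is disjoint from every minimal distal system \cite{Fu67}. Proximal pairs are dense in $Y\times Y$, so every distal factor map of $X$ is constant on the sets $\{\omega\}\times Y$. Hence $X_\infty=\Omega$.

In $\Z/N_j\Z$, let $K_j=\{0,1,\dots,m_j-1\}$, let $K_j'$ be the set of multiples of $m_j$, and let $t_j=(N_j-1)/2$. Note that $K_j'-K_j=\Z/N_j\Z$. Define clopen subsets of $\Omega$ by
\begin{align*}
A_j&=\{\omega:\ \omega_l\in K_l\text{ for }l<j,\ \ \omega_j=t_j\},\\
A_j'&=\{\omega:\ \omega_l\in K_l'\text{ for }l<j,\ \ \omega_j=t_j+c_j\}.
\end{align*}
Choose nonempty open sets $B_j,B_j'\subseteq Y$ with $B_j\cap S^{-n}B_j'=\emptyset$ whenever $|n|\le N_j$. Put
\[
U_1=\bigcup_jA_j\times B_j,\qquad U_2=\bigcup_jA_j'\times B_j' .
\]
The sets $\pi_\infty U_1$ and $\pi_\infty U_2$ are open, and $c_j\in R_p(A_j,A_j')$ for each $j$. So $R_p((\pi_\infty\bU)^\circ)=\Z$.

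Now let $n\in R_p(\bU)$, say $n\in R_p(A_l\times B_l,A_{l'}'\times B_{l'}')$, and look at the coordinate $j=\min(l,l')$. There are three cases.
\begin{itemize}
\item If $l<l'$, then $n\equiv-t_j\pmod{m_j}$. Thus $2n\equiv1\pmod{m_j}$, which forces $|n|\ge m_j/4$.
\item If $l>l'$, then $n\bmod N_j$ is one of the $m_j$ classes in $t_j+c_j-K_j$. This forces $|n|\ge N_j/4$.
\item If $l=l'$, then $n\equiv c_j\pmod{N_j}$ and $|n|>N_j$.
\end{itemize}
A residue class modulo $b$ contains at most $6N/b$ integers $n$ with $b/4\le|n|\le N$. So for each $j$, each case accounts for at most $6N/m_j$ elements of $[-N,N]$. Summing gives $|R_p(\bU)\cap[-N,N]|\le\varepsilon N$.
\end{proof}

\subsection{The interiors are necessary}

\begin{proof}[Proof of Theorem~\ref{thm:D}(ii)]
Let the $N_j$ be distinct primes, each at least $7$. Define subsets of $\Z/N_j\Z$ as follows, where $E^c$ denotes the complement of $E$:
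\[
(K_{1,j},K_{2,j},K_{3,j})=
\begin{cases}
\big(\Z/N_j\Z,\ \{0,1\},\ \{0,2\}^c\big)& j\equiv1\pmod3,\\
\big(\{0,1,3\},\ \Z/N_j\Z,\ \{0,-1,-3\}^c\big)& j\equiv2\pmod3,\\
\big(\{0,2\}^c,\ \{0,1\},\ \Z/N_j\Z\big)& j\equiv3\pmod3.
\end{cases}
\]
A \emph{progression} with difference $n$ is a triple $(x,x+n,x+2n)$. The sets have two properties.
\begin{itemize}
\item[(1)] For every $n$, the product $K_{1,j}\times K_{2,j}\times K_{3,j}$ contains a progression with difference $n$. This holds because $\{0,2\}$ contains no translate of $\{0,1\}$, and $\{0,-1,-3\}$ is not a translate of $\{0,1,3\}$.
\item[(2)] If $j\equiv i\pmod3$, then no progression in this product has $i$-th entry $0$. This follows from the relation $x_1+x_3=2x_2$.
\end{itemize}
For $i=1,2,3$, define the open set
\[
O_i=\bigcup_{j\equiv i\ (\mathrm{mod}\ 3)}\{\omega\in\Omega:\ \omega_l\in K_{i,l}\text{ for }l<j,\ \ \omega_j=0\}.
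\]
Its closure contains $\prod_lK_{i,l}$. Hence $R_p(\overline{O_1},\overline{O_2},\overline{O_3})=\Z$ by (1).

Suppose that $O_1\times O_2\times O_3$ contained a progression, with entries in the pieces indexed by $j_1,j_2,j_3$. These indices are distinct, and the coordinate $\min(j_1,j_2,j_3)$ would contradict (2). So $R_p(\bO)=\emptyset$. This already answers negatively the question about closures in \cite[Section 5.2]{GKLMRR}.

Let $\Omega_0$ be the residual invariant set of points whose orbits avoid the boundaries of $O_1,O_2,O_3$. Let $X$ be the closure of
\[
\Big\{\big(\omega,\,(1_{O_i}(\omega+n))_{i\le3,\,n\in\Z}\big):\ \omega\in\Omega_0\Big\}\subseteq\Omega\times\big(\{0,1\}^3\big)^\Z,
\]
with the odometer acting on the first factor and the shift on the second. The fibres of $X$ over $\Omega_0$ are single points, and these points are dense in $X$. Thus $X$ is a minimal almost one-to-one extension of $\Omega$. Such an extension is proximal, so $X_\infty=\Omega$.

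Let $U_i\subseteq X$ be the clopen set on which the symbol indexed by $(i,0)$ equals $1$. The compact set $\pi_\infty U_i$ contains $O_i\cap\Omega_0$, and hence contains $\overline{O_i}$. This gives $R_p(\pi_\infty\bU)=\Z$. If $U_1\cap T^{-n}U_2\cap T^{-2n}U_3$ were nonempty, it would contain a point lying over $\Omega_0$, and then $n\in R_p(\bO)$. Hence $R_p(\bU)=\emptyset$.
\end{proof}

\subsection{Two questions}

In the example for Theorem~\ref{thm:D}(i), the exceptional times come from pieces of $U_1$ and $U_2$ that accumulate on the boundaries of the projected sets. A density statement may survive if one stays away from those boundaries.

\begin{question}
In Theorem~\ref{thm:A}, let $K_i\subseteq(\pi U_i)^\circ$ be compact. Must $R_p(K_1,\dots,K_d)\setminus R_p(\bU)$ have zero upper Banach density?
\end{question}

Theorem~\ref{thm:C} characterizes the least step for a given tuple, but it does not supply a formula. Proposition~\ref{prop:relations} suggests a candidate.

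\begin{question}
Is the least step that suffices for $p$ equal to $1+s$, where $s$ is the largest degree of a polynomial $Q_i$ in an identity $\sum_iQ_i(x+p_i(y))=0$?
\end{question}

\end{document}
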